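\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newcommand{\bbA}{{\mathbb A}}
\newcommand{\bbO}{{\mathbb O}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\ok}{{\overline{k}}}
\newcommand{\rA}{{\mathrm A}}
\newcommand{\rD}{{\mathrm D}}
\newcommand{\rE}{{\mathrm E}}
\newcommand{\rF}{{\mathrm F}}
\newcommand{\rG}{{\mathrm G}}
\newcommand{\rM}{{\mathrm M}}
\newcommand{\Aut}{{\mathrm{Aut}}}
\newcommand{\Str}{{\mathrm{Str}}}
\newcommand{\Sym}{{\mathrm{Sym}}}
\newcommand{\Spin}{{\mathrm{Spin}}}
\newcommand{\SO}{{\mathrm{SO}}}
\newcommand{\SL}{{\mathrm{SL}}}
\newcommand{\GL}{{\mathrm{GL}}}
\newcommand{\tr}{{\mathrm{tr}}}
\newcommand{\calB}{{\mathcal B}}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\calH}{{\mathcal H}}

\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{thm}[subsection]{Theorem}

\begin{document}

\title[Groups of type $\rF_4$]{Stable rationality of groups of type $\rF_4$}
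\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $J$ be an Albert algebra over a field $k$ of characteristic zero. We prove
that the structure group of $J$ is a rational $k$-variety, and that the
automorphism group of $J$ is stably rational. Thus every $k$-group of type
$\rF_4$ is stably rational. In particular, it is $R$-trivial and has weak
approximation.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Throughout, the base field $k$ has characteristic 0. Let $J$ be an Albert
$k$-algebra, with cubic norm $N$. The group $A=\Aut(J)$ is simple of type
$\rF_4$, and all $k$-groups of this type arise in this way. It is the
stabilizer of $1$ in the structure group $G=\Str(J)$, the group of similitudes
of $N$. The group $G$ is connected and reductive of dimension 79, and its
derived group has type $\rE_6$.

A $k$-variety $X$ is rational if it is birational over $k$ to an affine space,
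and stably rational if $X\times\bbA^n$ is rational for some $n$. The
rationality problem asks which semi-simple groups have these properties, see
\cite{CP} and \cite{Vo}. A stably rational group is $R$-trivial: over each
extension of $k$, every rational point is joined to the identity by a rational
curve. Platonov found simply connected classical groups which are not
$R$-trivial (see \cite{Vo}), and Merkurjev \cite{M2} found adjoint ones. Groups
of type $\rG_2$ are rational.

For $\rF_4$ the difficulty lies with division algebras $J$. Alsaody, Chernousov
and Pianzola \cite{ACP1} and Thakur \cite{T3} proved that $G$ is $R$-trivial,
which settled the Tits--Weiss conjecture. The group $A$ is known to be
$R$-trivial if $J$ is a first Tits construction \cite{ACP2}, and also after $J$
is replaced by a suitable isotope \cite{T4}. To our knowledge, even the
$R$-triviality of a general group of type $\rF_4$ has remained open.

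\subsection{}
Loke and Savin \cite{LS} study the forms of an exceptional Lie algebra by means
of a dual pair in it. They identify rational conjugacy classes of the pair with
a fiber of a map in Galois cohomology, and they construct outer automorphisms
over $k$ from an algebra of degree 3 with a unitary involution. Our approach
to the rationality problem has similar features.

Let $E\subset J$ be a cubic \'etale subalgebra. The subgroup $H$ of $A$ fixing
$E$ pointwise has type $\rD_4$. It commutes with a torus $S\subset G$ of
dimension 3. Put $M=SH$ and $Y=G/M$. For each extension $F$ of $k$ there is an
exact sequence of pointed sets
\[
1\longrightarrow M(F)\longrightarrow G(F)\longrightarrow Y(F)\longrightarrow
H^1(F,M)\stackrel{\gamma}{\longrightarrow} H^1(F,G).
\]
We show that the kernel of $\gamma$ is trivial for every $F$. No Hasse
principle is available here, and a construction in the octonion plane takes its
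place. Taking $F=k(Y)$, we find that $G$ is birational to $M\times\bbA^{48}$.
Hence the stable birational class of $M$ depends neither on $E$ nor on the
choice of $J$ in its isotopy class. We may therefore compute it for a cyclic
$E$, where $M$ has outer automorphisms of order 3, and use the answer for a
generic $E$.

\begin{thm}\label{main}
Let $k$ be any field of characteristic $0$.
\begin{enumerate}[(i)]
\item If $A$ is a $k$-group of type $\rF_4$, then $A\times\bbA^{51}$ is
rational.
\item The structure group of an Albert $k$-algebra is rational. So are the
$k$-groups of Tits index $\rE_{7,1}^{78}$ and $\rE_{8,2}^{78}$.
\item A simply connected or adjoint $k$-group with trivial Tits algebras is
stably rational if it has type $\rD_4$, trialitarian forms included, or inner
type $\rE_6$.
\end{enumerate}
\end{thm}

\noindent It follows that all these groups are $R$-trivial, and have weak
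approximation for every finite set of inequivalent absolute values of $k$. We
do not decide whether $A$ itself is always rational. Besides the standard
theory of Albert algebras, the proof uses Thakur's theorem on cyclic subfields
(Section \ref{S:cyclic}) and the norm principle of Gille and Merkurjev
(Section \ref{S:norm}).

\section{Preliminaries}

\subsection{Birational geometry}\label{S:bir}
Varieties are geometrically irreducible, and $X\sim X'$ means that $X$ and $X'$
are birational over the base field. The letter $F$ denotes an extension of $k$.
As $k$ is arbitrary, whatever we prove over $k$ also holds over $F$. We shall
use the following facts.
\begin{enumerate}[(a)]
\item If the generic fiber of a dominant morphism $X\to X'$ is rational of
dimension $n$, then $X\sim X'\times\bbA^n$.
\item Let $X\to X'$ be a torsor under a connected $k$-group $C$. If
$X(F)\to X'(F)$ is onto for all $F$, then $X\sim X'\times C$. By Hilbert 90,
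this is so if $C=R_{L/k}\Gm$ for an \'etale algebra $L$.
\item A morphism between varieties of the same dimension is birational if it is
injective on the $\ok$-points of a dense open set.
\item Special orthogonal groups are rational. So are connected reductive groups
of absolute rank at most 2, because the variety of maximal tori and all tori of
dimension at most 2 are rational \cite{Vo}.
\end{enumerate}

\subsection{Albert algebras}\label{S:albert}
Our references are \cite{SV} and Chapter IX of \cite{BoI}. Let $T$ be the trace
of $J$, let $x^\#$ be the adjoint, and put $x\times y=(x+y)^\#-x^\#-y^\#$. A
non-zero $x$ has rank one if $x^\#=0$. The lines spanned by such elements form
a projective homogeneous $G$-variety $X$ of dimension 16, the octonion plane.

For $g\in G$ define $\nu(g)$ by $N(gx)=\nu(g)N(x)$. Let $g^\vee$ be the inverse
transpose of $g$ for the trace form. Then $g\mapsto g^\vee$ is an automorphism
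of $G$, and
\begin{equation}\label{cross}
gx\times gy=\nu(g)\,g^\vee(x\times y).
\end{equation}
If $a$ is invertible, then $U_a:x\mapsto 2a(ax)-a^2x$ lies in $G$, and
$\nu(U_a)=N(a)^2$.

For an invertible $u\in J$, the isotope $J^{\langle u\rangle}$ is the Albert
algebra on the space $J$ with identity $u$ and norm $N(u)^{-1}N$. It has the
same structure group and the same rank one elements as $J$. The group $G(\ok)$
is transitive on invertible elements, and $g\in G$ is an isomorphism from $J$
to $J^{\langle g1\rangle}$.

There is an octonion $k$-algebra $\bbO$ attached to $J$ with the following
property \cite{PR}. If $J_F$ has a primitive idempotent $e$, then $J_F$ is an
algebra $\calH_3(\bbO_F,\varrho)$ of 3 by 3 matrices, hermitian with respect to
a diagonal matrix $\varrho$, in which $e$ is the first diagonal idempotent. We
write $n$ and $\tr$ for the norm and trace of $\bbO$.

\subsection{Cubic subalgebras}\label{S:cubic}
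The cubic \'etale subalgebras of $J_\ok$ form a single orbit $\calE$ of $A$ in
a Grassmannian. A general element of $J$ lies in exactly one of them. Hence the
tautological bundle over $\calE$ is birational to $J$, that is,
\begin{equation}\label{calE}
\calE\times\bbA^3\sim\bbA^{27}.
\end{equation}

Fix $E\in\calE(k)$, and let $V$ be its orthogonal complement. Identify $J_\ok$
with $\calH_3(\bbO_\ok)$ so that $E_\ok$ is spanned by the diagonal idempotents
$e_1,e_2,e_3$. We always take $\{i,j,l\}=\{1,2,3\}$. Then
$V_\ok=V_1\oplus V_2\oplus V_3$, where $V_i$ consists of the matrices $[x]_i$,
$x\in\bbO_\ok$, supported at the entries $(j,l)$ and $(l,j)$. For
$x=\sum\xi_ie_i+\sum[x_i]_i$ we have
\begin{align}
N(x)&=\xi_1\xi_2\xi_3-\textstyle\sum\xi_in(x_i)+\tr(x_1x_2x_3),\label{norm}\\
e_i\times x&=\xi_le_j+\xi_je_l-[x_i]_i.\label{side}
\end{align}
Let $P_i=\ok e_j+\ok e_l+V_i$ be the space annihilated by $e_i$. Its elements
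of rank at most one form the irreducible quadratic cone $\xi_j\xi_l=n(x_i)$.

Let $H\subset A$ be the pointwise stabilizer of $E$. It is a form of $\Spin_8$,
and the $V_i$ are its three irreducible representations of dimension 8. Let
$M\subset G$ be the $k$-subgroup which preserves each line $\ok e_i$. An
element $g$ of $M$ acts on $E$ as multiplication by $m(g)=g1$. For
$a=\sum a_ie_i$, the operator $U_a$ multiplies $e_i$ by $a_i^2$ and $V_i$ by
$a_ja_l$. Thus $m(U_a)=a^2$, and the sequence
\begin{equation}\label{seq}
1\longrightarrow H\longrightarrow M\stackrel{m}{\longrightarrow}
R_{E/k}\Gm\longrightarrow 1
\end{equation}
is exact. In particular, $M$ is connected of dimension 31. The operators $U_a$
form a central torus $S$ in $M$, and $M=SH$. The homomorphisms $a\mapsto U_a$
and $a\mapsto a^\#$ have the same kernel $\{\pm1\}$, so $S\cong R_{E/k}\Gm$.
The intersection $S\cap H$ has order 4, so $M/S$ is the adjoint group of $H$.

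\section{Subalgebras of dimension nine}

\subsection{}
Call $v=\sum[x_i]_i\in V_\ok$ \emph{regular} if
\[
n(x_1)n(x_2)n(x_3)\neq0\quad\text{and}\quad
\tr(x_1x_2x_3)^2\neq4\,n(x_1)n(x_2)n(x_3).
\]
By \eqref{norm}, this open condition depends only on $J$, $E$ and $v$. It is
preserved by $H$, by the Galois group, and by rescaling the $x_i$. Let $B_v$ be
the subalgebra generated by $E$ and $v$. It contains each $[x_i]_i$, so
rescaling the $x_i$ does not change it.

\begin{lemma}\label{L:nine}
If $v$ is regular, then $B_v$ is isomorphic over $\ok$ to the Jordan algebra
$\rM_3(\ok)^+$. These subalgebras form one $H$-orbit $\calB$ in a Grassmannian.
It is defined over $k$, and $\calB\times\bbA^6\sim\bbA^{24}$.
\end{lemma}

\begin{proof}
The group $\Spin_8$ is transitive on pairs of vectors of norm one in
$V_2\times V_3$. Hence we may assume that $x_2=x_3=1$. Then
$B_v=\calH_3(\ok[x_1])$, and $\ok[x_1]\cong\ok\times\ok$ since $v$ is regular.
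All such subalgebras of $\bbO_\ok$ are conjugate under
$\Aut(\bbO_\ok)\subset H(\ok)$. Thus the $B_v$ form one orbit, which is Galois
stable. If $v'\in B_v\cap V_\ok$ is regular, then $B_{v'}=B_v$ by dimension. So
the vector bundle of rank 6 over $\calB$ with fibers $B\cap V$ maps
birationally to $V$.
\end{proof}

\subsection{Tits construction}\label{S:tits}
Let $B\in\calB(k)$. Then $B$ is the algebra $\Sym(D,\tau)$ of symmetric
elements in an Azumaya algebra $D$ of degree 3 over a quadratic \'etale
$k$-algebra $K$, where $\tau$ is a unitary involution. Write $c\mapsto\bar c$
for the conjugation of $K$, and $N_D$, $T_D$ for the reduced norm and trace.
The algebra $J$ is recovered from $B$ by the Tits construction (Section 39 in
\cite{BoI}). That is, $J=B\oplus D$ and
\begin{equation}\label{tits}
N(b,x)=N_D(b)+\mu N_D(x)+\overline{\mu N_D(x)}-T_D\big(b\,x\,u_0\,\tau(x)\big)
\end{equation}
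for some $u_0\in B$ and $\mu\in K^\times$ with $N_D(u_0)=\mu\bar\mu$. The
pointwise stabilizer of $B$ in $A$ is a form of $\SL_3$.

The centralizer of $E$ in $D$ is $EK=E\otimes K$, and its symmetric elements
are those of $E$. Any two $K$-embeddings of $EK$ in $D$ are conjugate by an
element of $D^\times$. Indeed, the intertwiners form a $k$-vector space which
has invertible elements over $\ok$, and hence over $k$.

The next lemma is known, see \cite{GP} and \cite{T1}. The existence of the
element $y$ in its proof is due to Merkurjev \cite{M1}. We include a direct
argument.

\begin{lemma}\label{L:extend}
For every $d\in D^\times$, the map $b\mapsto db\tau(d)$ on $B$ extends to an
element of $G(k)$.
\end{lemma}

\begin{proof}
Consider the unitary involution $x^*=u_0\tau(x)u_0^{-1}$. The map
$s\mapsto ds+sd^*$ is a $k$-linear endomorphism of $\Sym(D,*)$, equal to $2$ if
$d=1$. Hence, for $d$ in a dense open subset of the $k$-space $D$, there is an
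invertible $s=s^*$ with $ds+sd^*=1$. Every element of $D^\times$ is a product
of two invertible elements of this subset, so we may assume that $s$ exists.

Put $z=ds$ and $\delta=N_D(d)$. Then $z^*=1-z$ commutes with $z$. Therefore
$y=z(z^*)^{-1}$ satisfies $yy^*=1$, that is, $yu_0\tau(y)=u_0$. Since
$N_D(s)\in k$, we have $N_D(y)=\delta/\bar\delta$. Now the map
\[
(b,x)\mapsto\big(db\tau(d),\ \bar\delta\,\tau(d)^{-1}xy\big)
\]
multiplies each term of \eqref{tits} by $\delta\bar\delta$.
\end{proof}

\section{Rational conjugacy}

\subsection{}
A \emph{triangle} is an ordered triple of lines in $J_\ok$, spanned by rank one
elements $p_1,p_2,p_3$ with $N(p_1+p_2+p_3)\neq0$. The choice of generators is
immaterial, since $N(\sum a_ip_i)=a_1a_2a_3N(\sum p_i)$. We let the Galois
group permute the three indices as it permutes the $e_i$. Then the triangles
form an open subvariety $Y$ of $R_{E/k}(X_E)$. A point of $Y(k)$ is represented
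by a $k$-linear map $\phi:E\to J$ with $\phi(e_i)=p_i$. The inclusion of $E$
gives a base point $y_0$, whose stabilizer is $M$.

\begin{lemma}\label{L:Y}
\begin{enumerate}[(i)]
\item If $\phi$ represents a triangle, then $\phi$ embeds $E$ as a subalgebra
of $J^{\langle\phi(1)\rangle}$.
\item The variety $Y$ is isomorphic to $G/M$, and $Y\sim\bbA^{48}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Passing to the isotope, assume that $p_1+p_2+p_3=1$. Then
$1-T(p_i)=N(1-p_i)=N(p_j+p_l)=0$. An element of rank one and trace 1 is an
idempotent. As $p_j+p_l=1-p_i$ is also an idempotent, $p_j$ and $p_l$ are
orthogonal. This gives (i).

The group $G(\ok)$ is transitive on invertible elements, and $A(\ok)$ is
transitive on ordered triples of orthogonal primitive idempotents. Hence
$Y=G/M$. Over each field factor of $E$, the projective homogeneous variety $X$
has a point, so it contains $\bbA^{16}$ as an open cell. Restriction of scalars
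gives (ii).
\end{proof}

\subsection{}
We say that a triangle $(r_1,r_2,r_3)$ is \emph{regularly inscribed} in $y_0$
if $r_i\in P_i$ for all $i$, and the $V$-component of $r_1+r_2+r_3$ is regular.
The set of such triangles is stable under $M(\ok)=S(\ok)H(\ok)$. We may
therefore define, for $g\in G(\ok)$, a triangle $r$ to be regularly inscribed
in $gy_0$ if $g^{-1}r$ is regularly inscribed in $y_0$.

If $y$ is represented by $\phi$, we can choose $g$ with $ge_i=\phi(e_i)$. It is
an isomorphism from $(J,E)$ to $(J^{\langle\phi(1)\rangle},\phi(E))$ over
$\ok$. So the condition for $y$ is the condition for $y_0$, applied to this
isotope and this subalgebra.

\begin{lemma}\label{L:inscribed}
Let $y,r\in Y(k)$. If $r$ is regularly inscribed in $y$, then $r\in G(k)y$.
\end{lemma}

\begin{proof}
After passing to an isotope we may assume that $y=y_0$. Let $\psi:E\to J$
represent $r$, put $u=\psi(1)$, and let $v$ be the $V$-component of $u$. As
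$\psi(e_i)\in P_i$, the $V$-component of $\psi(e_i)$ is the $V_i$-component of
$v$. Hence $\psi(E)$ is contained in $B_v=\Sym(D,\tau)$.

Three matrices of size 3 and rank one with sum $1$ are orthogonal idempotents.
Applied to the $\psi(e_i)u^{-1}$, this shows that $a\mapsto\psi(a)u^{-1}$
extends to a $K$-embedding of $EK$ in $D$. Choose $d\in D^\times$ with
$\psi(a)u^{-1}=dad^{-1}$ for all $a\in E$, and put $w=d^{-1}u\tau(d)^{-1}$.
Then
\[
\psi(a)=d\,(aw)\,\tau(d).
\]
In particular, $aw$ is symmetric for every $a\in E$. Thus $w$ commutes with
$E$, and $w\in E^\times$. The element of $G(k)$ given by Lemma \ref{L:extend}
now carries the line of $e_i$ to the line of $\psi(e_i)$.
\end{proof}

For two triangles represented by embeddings of $E$ in $J$ itself, the following
conjugacy is the Skolem--Noether theorem of Garibaldi and Petersson \cite{GP}.
We need it for arbitrary triangles. We compare two of them by intersecting
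their corresponding sides.

\begin{prop}\label{P:conj}
The group $G(F)$ is transitive on $Y(F)$ for every $F$. Consequently
\[
G\sim M\times\bbA^{48}.
\]
\end{prop}

\begin{proof}
For the first assertion we may take $F=k$. Given triangles $y=(p_i)$ and
$z=(q_i)$, let $y\wedge z$ be the triple
\[
r_i=(p_j\times p_l)\times(q_j\times q_l).
\]
The operation is symmetric in $y$ and $z$, and commutes with the Galois action.
By \eqref{cross}, it commutes with $G$ up to scalars. Let
$\Omega\subset(Y\times Y)_\ok$ be the set of pairs such that $y\wedge z$ is a
triangle regularly inscribed in $y$. It is $G$-stable, and its fiber over $y_0$
is open in $Y$. Hence $\Omega$ is open.

We claim that $\Omega$ is not empty. Take $y=y_0$. Then $r_i=e_i\times f_i$,
where $f_i=q_j\times q_l$. If $z=gy_0$, then $(f_i)=g^\vee y_0$. So $(f_i)$
runs through all triangles, and these are dense in $X^3$. Let $Q_i$ be the
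quadric of rank one lines in $P_i$. By \eqref{side}, $f\mapsto e_i\times f$
defines a rational map from $X$ to $Q_i$ which restricts to a bijection of
$Q_i$. Thus the triples $y_0\wedge z$ are dense in the irreducible variety
$Q_1\times Q_2\times Q_3$. On this variety, to be a triangle is an open
condition, satisfied by $(e_2,e_3,e_1)$. Regularity of the $V$-component of
$\sum r_i$ is another open condition, satisfied by $r_i=e_j+n(x_i)e_l+[x_i]_i$
whenever $\sum[x_i]_i$ is regular. The claim follows.

Let $\Omega'$ be the set of $(y,z)$ such that both $(y,z)$ and $(z,y)$ lie in
$\Omega$. It is a dense open $G$-stable set. If $y,z\in Y(k)$ and
$(y,z)\in\Omega'$, then $y\wedge z\in Y(k)$ is conjugate under $G(k)$ to both
$y$ and $z$, by Lemma \ref{L:inscribed}. Now let $y,z\in Y(k)$ be arbitrary.
The fibers of $\Omega'$ over $y$ and $z$ are dense open sets, and $Y(k)$ is
dense by Lemma \ref{L:Y}. A $k$-point in both fibers is conjugate to $y$ and to
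$z$. This proves the first assertion. The second follows from
Section \ref{S:bir}(b) and Lemma \ref{L:Y}(ii).
\end{proof}

\section{Outer automorphisms}

\subsection{}\label{S:outer}
Assume that $E$ is cyclic, that is, it has a $k$-automorphism $\sigma$ of
order 3. We allow $E=k^3$. Let $M_\sigma$ be the $k$-variety of all $g\in G$
which carry the line of $e_i$ to the line of $\sigma(e_i)$ for each $i$. Over
$\ok$ it is the coset $\sigma_0M$, where $\sigma_0$ is conjugation by a cyclic
permutation matrix. Its elements induce triality on $H$. They satisfy
$ga=g(1)\sigma(a)$ for $a\in E$, and hence
\begin{equation}\label{cube}
g^3(1)=N(g1)\cdot1=\nu(g)\cdot1.
\end{equation}

It is known that $M_\sigma(k)$ is not empty \cite{GP}. The use of an extension
of $\sigma$ to produce an invariant subalgebra of dimension 9 comes from
Thakur's work on $R$-triviality, see \cite{T1} and \cite{T3}. We turn it into a
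birational description of the whole coset.

\begin{prop}\label{P:cyclic}
If $E$ is cyclic, then $M$ is rational.
\end{prop}

\begin{proof}
Let $Z\subset\calB\times M_\sigma$ consist of the pairs $(B,g)$ such that $g$
preserves $B\cong\rM_3(\ok)^+$ and acts on it by $b\mapsto d'bd''$ for some
$d',d''\in\GL_3(\ok)$. The automorphisms of $\rM_3(\ok)^+$ are generated by
conjugations and the transpose, so the condition does not depend on the
identification. The set $Z$ is Galois stable and $H$-stable, where $H$ acts on
$M_\sigma$ by conjugation. It is thus a homogeneous bundle over $\calB$. We
first determine its fibers.

Let $B=\Sym(D,\tau)$ be a point of $\calB(F)$, and write $E$ for $E_F$. Let
$S_B\subset\GL(B)$ be the image of the torus $\Gm\times R_{EK/F}\Gm$, where
$(\lambda,c)$ acts by $b\mapsto\lambda cb\tau(c)$. The kernel of this action
consists of the pairs with $c\in K$ and $\lambda c\bar c=1$, so it is
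$R_{K/F}\Gm$. Hence points of $S_B$ over any field lift to pairs $(\lambda,c)$,
and $S_B\times\bbA^2\sim\bbA^7$.

Let $C_B\subset M_F$ be the group of all $g\in G_F$ which preserve $B$ and act
on it by an element of $S_B$. By Lemma \ref{L:extend}, the map $C_B\to S_B$ is
onto on points over every extension of $F$. Its kernel is a form of $\SL_3$.
By Section \ref{S:bir}(b) and (d),
\[
C_B\sim S_B\times\bbA^8\sim\bbA^{13}.
\]

Choose $d\in D^\times$ with $da=\sigma(a)d$ for $a\in E$. Applying $\tau$ gives
$a\tau(d)=\tau(d)\sigma(a)$. Hence $d\tau(d)$ commutes with $E$ and lies in
$E$, and $da\tau(d)=\sigma(a)d\tau(d)$. So an extension $g_B\in G(F)$ of
$b\mapsto db\tau(d)$ belongs to $M_\sigma(F)$. If a map $b\mapsto d'bd''$
preserves the lines of the three diagonal idempotents, then $d'$ and $d''$ are
diagonal. It follows that the fiber of $Z$ over $B$ is $g_BC_B$.

Taking for $B$ the generic point of $\calB$, and using Lemma \ref{L:nine}, we
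see that $Z$ is a variety and
\[
Z\sim\calB\times\bbA^{13}\sim\bbA^{31}.
\]
Taking $B=B_v$ for a regular $v\in V$, we see that $M_\sigma$ has a $k$-point,
so $M_\sigma\cong M$. It remains to show that the projection $Z\to M_\sigma$ is
injective on a dense open set.

Let $(B,g)\in Z(\ok)$. Then $g$ acts on $B$ by $b\mapsto\lambda db\tau(d)$,
where conjugation by $d$ induces $\sigma$ on $EK$. The element $d^3$
centralizes $EK$ and commutes with $d$, so $d^3\in K$. Thus $g^3$ is a scalar
on $B$, and \eqref{cube} gives
\[
B\subseteq\ker(g^3-\nu(g)).
\]
On the open set where this kernel has dimension 9, the element $g$ determines
$B$. To see that this set is not empty, let $t$ be a general element of a
maximal torus of $\Aut(\bbO_\ok)$. Then $t$ and $t^3$ have the same fixed
algebra $K_0\cong\ok\times\ok$. Let $t$ act on the matrix entries of $J_\ok$,
and put $g=\sigma_0t$ and $B=\calH_3(K_0)$. Then $(B,g)\in Z$, and $B$ is the
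fixed space of $g^3=t^3$.
\end{proof}

\subsection{}\label{S:cyclic}
Thakur \cite{T2} proved that every Albert division algebra over a field has an
isotope containing a cyclic cubic subfield. An Albert algebra which is not a
division algebra contains $k^3$. Thus, in all cases, some isotope of $J$ has a
cyclic cubic \'etale subalgebra.

\begin{prop}\label{P:str}
The group $G$ is rational. For every cubic \'etale subalgebra $E$ of $J$,
cyclic or not, $M\times\bbA^{48}$ is rational.
\end{prop}

\begin{proof}
Isotopes have the same structure group. So the first assertion follows from
Propositions \ref{P:conj} and \ref{P:cyclic}, applied to a cyclic subalgebra of
an isotope. Proposition \ref{P:conj}, applied to $E\subset J$, then gives the
second.
\end{proof}

\section{Forms of type $\rD_4$}

\subsection{}\label{S:norm}
Let $E$ again be arbitrary. In order to pass from $M$ to $H$, we determine the
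image of $m$ on rational points. For a connected group $C$ over a field $L$,
let $RC(L)$ be the subgroup of $C(L)$ consisting of the points joined to the
identity by a rational curve. If $C$ is rational, then $RC(L)=C(L)$.

The norm principle of Gille and Merkurjev (Theorem 3.9 in \cite{M1}, see also
\cite{Gi}) is the following statement. Let $f:C\to C'$ be a surjection from a
connected reductive $F$-group to a torus, with connected kernel, and let $L/F$
be a finite extension. Then
\[
N_{L/F}\big(f(RC(L))\big)\subseteq f(RC(F)).
\]

\begin{lemma}\label{L:mult}
For every $F$ we have $m(M(F))=F^\times\cdot n\big((\bbO\otimes E_F)^\times\big)$.
\end{lemma}

\begin{proof}
Let $L$ be a field factor of $E_F$. The projection $E_F\to L$ corresponds to a
primitive idempotent $e$ of $E_L$, which we take as $e_1$. The spaces $P_1$ and
$V_1$ are then defined over $L$. Put $q(x)=N(e+x)$ for $x\in P_1$. By
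Section \ref{S:albert}, $q$ is the orthogonal sum of a hyperbolic plane and a
scalar multiple of $n_L$. Moreover $N(\xi e+x)=\xi q(x)$.

Let $g\in M(F)$, put $w=m(g)$, and let $w_L$ be the image of $w$ in $L$. Then
$ge=w_Le$, $gP_1=P_1$ and $\nu(g)=N(w)$. Hence $w_Lq(gx)=N(w)q(x)$. By Witt
cancellation, $N(w)/w_L$ is a similarity factor of $n_L$. Since $n$ represents
1, it is a value of $n_L$. This holds for every factor $L$, so the left side is
contained in the right side.

For the converse, let $\Gamma\subset M_L$ be the inverse image under $m$ of the
torus of elements $e+t(1-e)$. It is the product of $H_L=\Spin(V_1)$ and the
central one-parameter subgroup $t\mapsto U_{e+t(1-e)}$. The two factors meet in
the group generated by $U_{2e-1}$, which is the kernel of
$\Spin(V_1)\to\SO(V_1)$. Thus $\Gamma$ is the special Clifford group of
$(V_1,q)$, and $m$ restricts to the spinor norm. The group $\Gamma$ is
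rational, being a $\Gm$-torsor over $\SO(V_1)$.

Let $c\in n(\bbO_L^\times)$. There is an extension $L'/L$ of degree at most 2
which splits $\bbO$, and such that $c=N_{L'/L}(c')$ for some $c'\in L'$.
Indeed, we take $L'=L$ if $\bbO_L$ is split, and a suitable quadratic subfield
of $\bbO_L$ otherwise. Over $L'$ the form $q$ is hyperbolic of dimension 10, so
the 8-dimensional subspace $V_1$ is isotropic. Therefore the spinor norm
$\Gamma(L')\to L'^\times$ is onto, and $e+c'(1-e)\in m(RM(L'))$. By the norm
principle for \eqref{seq}, the group $m(M(F))$ contains
\[
N_{L'/F}\big(e+c'(1-e)\big)=N_{L/F}\big(e+c(1-e)\big)=N(\tilde c)\,\tilde c^{\,-1}.
\]
Here $\tilde c\in E_F$ has component $c$ in $L$ and component 1 in the other
factors. The last equality holds because, over $\overline F$, the $i$-th
coordinate of each side is $\tilde c_j\tilde c_l$. As $M$ contains the scalars,
$m(M(F))$ contains $F^\times$, and hence $\tilde c$. These elements generate
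the right side.
\end{proof}

We now use a fiber product over the group of multipliers. This device is
familiar from Merkurjev's work on the rationality of spinor groups of Pfister
neighbors.

\begin{prop}\label{P:D4}
For every cubic \'etale subalgebra $E$ of $J$, the variety $H\times\bbA^{51}$
is rational.
\end{prop}

\begin{proof}
Let $O$ be the $k$-variety of invertible elements in the 24-dimensional space
$\bbO\otimes E$. Let $\Sigma\subset O$ be defined by the condition that $n(x)$
is a scalar. Over $\ok$ it consists of the triples of octonions with the same
non-zero norm, so it is irreducible of dimension 22. Choose a basis
$1,\theta_1,\theta_2$ of $E$, and write $x=a_0+a_1\theta_1+a_2\theta_2$ with
$a_0,a_1,a_2\in\bbO$. With $n(\cdot,\cdot)$ the polar form of $n$,
\[
n(x)=n(a_0)+n(a_0,a_1)\theta_1+n(a_0,a_2)\theta_2+n(a_1\theta_1+a_2\theta_2).
\]
At a general point of $\Sigma$ the elements $a_1$ and $a_2$ are linearly
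independent. For such $a_1$ and $a_2$, the condition that $n(x)$ is a scalar
consists of two independent affine linear equations for $a_0$. Hence
$\Sigma\sim\bbA^{22}$.

Now put
\[
W=\{(g,\lambda,x)\in M\times\Gm\times O\ :\ m(g)=\lambda n(x)\}.
\]
The projection $W\to\Gm\times O$ is an $H$-torsor. It is onto on $F$-points by
Lemma \ref{L:mult}, so $W\sim H\times\bbA^{25}$. By the same lemma, the fiber
of $W\to M$ over an $F$-point has an $F$-point $(\lambda_0,x_0)$. The map
$(\lambda,x)\mapsto x_0^{-1}x$ identifies this fiber with $\Sigma_F$. So
$W\sim M\times\bbA^{22}$. Multiplying by $\bbA^{26}$, we get
$H\times\bbA^{51}\sim M\times\bbA^{48}$, which is rational by
Proposition \ref{P:str}.
\end{proof}

\section{Forms of type $\rF_4$ and $\rE_n$}

\subsection{}
Let
\[
\widetilde A=\{(E,g)\in\calE\times A\ :\ g\text{ fixes $E$ pointwise}\}.
\]
This is a homogeneous bundle over $\calE$ with connected fibers, and hence a
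variety of dimension $24+28=52$. On the open set where the fixed space of $g$
has dimension 3, the element $g$ determines $E$. This set is not empty, because
zero is not a weight of $\Spin_8$ in any $V_i$. Since $\dim A=52$, we have
$\widetilde A\sim A$.

The generic fiber of $\widetilde A\to\calE$ is the group $H$ attached to the
generic cubic subalgebra of $J_{k(\calE)}$. Proposition \ref{P:D4} over the
field $k(\calE)$, together with \eqref{calE}, gives
\[
A\times\bbA^{51}\sim\calE\times\bbA^{79}\sim\bbA^{103}.
\]
This is part (i) of Theorem \ref{main}.

\subsection{}
The structure group was treated in Proposition \ref{P:str}. We finish the proof
of Theorem \ref{main} by going through the remaining types.

\begin{enumerate}[(a)]
\item $\rD_4$. A simply connected group of this type with trivial Tits algebras
is the automorphism group of a twisted composition over a cubic \'etale algebra
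$E$. By the Springer construction it is the group $H$ of some pair $E\subset J$
(Sections 38.A and 44 in \cite{BoI}). It is stably rational by
Proposition \ref{P:D4}. Its adjoint group is $M/S$, and
$M/S\times\bbA^3\sim M$ because $S\cong R_{E/k}\Gm$. So the adjoint group is
stably rational by Proposition \ref{P:str}.

\item $\rE_6$. A simply connected group of inner type with trivial Tits
algebras is the kernel $G_1$ of $\nu$ for some $J$ (see Section 3 in
\cite{Ga}). Its adjoint group is $G/\Gm$, and $G/\Gm\times\bbA^1\sim G$ is
rational. Let $J^\times$ and $J^1$ be the varieties $N\neq0$ and $N=1$. We have
an isomorphism
\[
G_1\times J^\times\longrightarrow G\times J^1,\qquad
(h,x)\mapsto(g,\,g^{-1}x),\quad\text{where } g=N(x)U_x^{-1}h.
\]
The map $x\mapsto k[x]$ from $J^1$ to $\calE$ has generic fiber birational to a
torus of dimension 2, so $J^1\sim\calE\times\bbA^2$. By \eqref{calE} and
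Proposition \ref{P:str}, $G_1\times\bbA^{27}$ is rational.

\item $\rE_7$ and $\rE_8$. Let $C$ have index $\rE_{7,1}^{78}$ or
$\rE_{8,2}^{78}$. Let $S_0$ be a maximal split torus of $C$, with centralizer
$C_0$. The big cell and Hilbert 90 give $C\sim C_0/S_0\times\bbA^r$, where
$r=\dim C-78\geq55$. The group $C_0/S_0$ has inner type $\rE_6$. Its Tits
algebras are trivial, since a root space of $S_0$ is an absolutely irreducible
representation of $C_0$ of dimension 27 defined over $k$. By (b), $C$ is
rational.
\end{enumerate}

\end{document}
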